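\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathfrak P}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\parskip=\medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{On the prime terms of linear recurrence sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that almost all Tribonacci numbers are composite. More generally, consider a non-degenerate integer linear recurrence sequence of order $d=3$ or $d\geq5$ whose characteristic polynomial has Galois group $S_d$. We show that, for some $\delta>0$, all but $O(N/(\log N)^\delta)$ of its first $N$ terms have more than $\delta\log\log N$ distinct prime factors. The proof uses the recently established Riemann Hypothesis for Dedekind zeta functions, and needs no further hypothesis.
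\end{abstract}

\maketitle

\section{Introduction and statement of results}

How often is a term of a linear recurrence sequence prime? If the terms grow exponentially, the usual heuristics allow only $O(\log N)$ primes among the first $N$ terms (see \cite{gg}). For divisibility sequences, such as $2^n-1$ and the Fibonacci numbers, a large prime term must have a prime index, so the count is certainly $o(N)$. Without such structure, even this weak bound is a well-known problem. Call a sequence \textit{non-degenerate} if no quotient of two distinct characteristic roots is a root of unity.

\begin{conjecture}\label{conj}
If $(u_n)$ is a non-degenerate integer linear recurrence sequence of order at least two, then the integers $n$ for which $|u_n|$ is prime have asymptotic density $0$.
\end{conjecture}

Questions of this kind go back to Hooley \cite[Chapter 7]{hooleybook}, who settled the case of the Cullen numbers $n2^n+1$, where there is a repeated root. J\"arviniemi and Ter\"av\"ainen \cite{jt} treated the sequences $a^n-b$. They assumed both the Generalized Riemann Hypothesis (GRH) and a conjectural Brun--Titchmarsh inequality for the Chebotarev density theorem.

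For sequences of higher order, the closest earlier work concerns the set of primes that divide at least one term. Roskam \cite{roskam} showed that this set has positive lower density for generic sequences, assuming a generalization of Artin's conjecture. J\"arviniemi \cite{jarviniemi} proved the same under GRH when the characteristic polynomial has Galois group $S_d$ with $d\geq 3$. These results do not give Conjecture \ref{conj}. To sieve the sequence, we must know how many indices each prime removes, and that different primes do not keep removing the same ones. As far as we know, the conjecture has been open for the Tribonacci numbers even under GRH.

We prove the conjecture, in a quantitative form, for generic sequences of order three and of every order from five on.

\begin{theorem}\label{main}
Let $f\in\Z[Y]$ be monic of degree $d$ with Galois group $S_d$, where $d=3$ or $d\geq5$, and suppose that $f$ is not of the form $Y^3-m$. Let $(u_n)$ be an integer sequence, not identically zero, that satisfies the recurrence with characteristic polynomial $f$. Then there is a constant $\delta>0$ such that
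\begin{equation}\label{mainbound}
\#\{n\leq N: u_n\text{ is divisible by at most }\delta\log\log N\text{ primes}\}\ll\frac{N}{(\log N)^{\delta}}.
\end{equation}
In particular, $|u_n|$ is prime for $O(N/(\log N)^\delta)$ values of $n\leq N$.
\end{theorem}

These sequences are non-degenerate (see Section 4), so they have finitely many zero terms by the Skolem--Mahler--Lech theorem. Thus almost all of their terms are composite. The polynomials
$$Y^3-Y^2-Y-1,\qquad Y^3-Y-1,\qquad Y^3-Y^2-1$$
are irreducible, with discriminants $-44$, $-23$ and $-31$. So the theorem applies to the Tribonacci, Padovan, Perrin and Narayana sequences, and to the sequences obtained from them by changing the initial values. We deduce it from a result in which $f$ need not be irreducible.

\begin{theorem}\label{general}
Let $f\in\Z[Y]$ be monic, with distinct nonzero roots $\alpha_1,\dots,\alpha_d$. Let $u_n=\sum_i c_i\alpha_i^n$ be an integer sequence in which every $c_i$ is nonzero. Suppose that
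\begin{enumerate}
\item[(H1)] the numbers $\alpha_2/\alpha_1,\dots,\alpha_d/\alpha_1$ are multiplicatively independent;
\item[(H2)] some element of the Galois group of $f$ has exactly two orbits on the roots, and their sizes are unequal and not both odd.
\end{enumerate}
Then \eqref{mainbound} holds for some $\delta>0$.
\end{theorem}

For example, $2^n+F_n$ is composite for almost all $n$, where $F_n$ is the $n$th Fibonacci number. No permutation of two or of four letters satisfies (H2). We therefore prove nothing about orders two and four, and in particular nothing about Hooley's sequence $2^n+5$.

We rely on one recent result, the Riemann Hypothesis for Dedekind zeta functions. It was proved in the preprint \cite{erh}, and another proof is given in \cite{erh2}. It enters only through Lemma \ref{cheb}. A reader who prefers not to rely on these preprints may read both theorems as conditional on GRH alone.

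From \cite{jarviniemi} we take the idea of using primes $p$ modulo which $f$ has two irreducible factors, so that a suitable shift of $n$ rescales the two parts of $u_n$. The main new step is Lemma \ref{key}. It shows that the zeros of $u_n$ modulo such a prime typically contain a set of density about $1/p$ whose nontrivial Fourier coefficients are smaller by a power of $p$. This allows us to sieve without any information about how the zeros vary with $p$. For $a^n-b$ the zeros form at most one residue class, so nothing similar is true, and this is why the extra hypothesis appears in \cite{jt}.

We use the following notation. The letters $p$, $q$ and $\ell$ denote primes. An integer is $y$-smooth if it has no prime factor exceeding $y$. We write $e(t)=e^{2\pi it}$, and $\E$ denotes an average over a finite set or over a period. Every multiplicative character, including the trivial one, vanishes at $0$. Implied constants may depend on the sequence.

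\section{Preliminary lemmas}

In this section, we select the primes with which we will sieve. Until the end of the proof of Theorem \ref{general}, we fix a sequence satisfying its hypotheses.

Let $K$ be the splitting field of $f$, and let $\sigma$ be as in (H2). If just one orbit of $\sigma$ has even size, call that size $b$. If both do, let $b$ be the larger size. Put $a=d-b$ and $L=\lcm(a,b)$. Then $b$ and $L$ are even, $b\nmid a$, and $\sigma$ has order $L$. We rename the roots as $\beta_i$ ($i \bmod a$) and $\gamma_j$ ($j\bmod b$), in such a way that $\sigma\beta_i=\beta_{i+1}$ and $\sigma\gamma_j=\gamma_{j+1}$. Then
$$u_n=V(n)+W(n),\qquad V(n)=\sum_{i}B_i\beta_i^n,\qquad W(n)=\sum_jC_j\gamma_j^n.$$
The coefficients are determined by the rational numbers $u_0,\dots,u_{d-1}$ through a Vandermonde system. Hence they lie in $K$ and satisfy $\sigma B_i=B_{i+1}$ and $\sigma C_j=C_{j+1}$. Define
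$$\nu=\frac{(\prod_j\gamma_j)^{L/b}}{(\prod_i\beta_i)^{L/a}},\qquad
\theta=\left(\frac{\prod_{j\text{ even}}\gamma_j}{\prod_{j\text{ odd}}\gamma_j}\right)^{L/b},$$
so that $\sigma\nu=\nu$ and $\sigma\theta=\theta^{-1}$. Let $\mathcal S$ be the set of all the numbers
$$\frac{\beta_i}{\beta_{i'}},\qquad\frac{\gamma_j}{\gamma_{j'}},\qquad\frac{\gamma_{j+a}\,\gamma_{j'}}{\gamma_j\,\gamma_{j'+a}}\qquad(i\neq i',\ j\neq j').$$
Each element of $\mathcal S\cup\{\nu,\theta\}$ is a monomial in the roots whose exponents have sum zero and do not all vanish. (In the last quotient, $\gamma_{j+a}$ does not cancel because $b\nmid a$.) By (H1), none of them is a root of unity.

We discard the prime $2$, the primes that ramify in $K$, and the finitely many primes above which some root or coefficient is not a unit. Let $\mathcal P$ be the set of the remaining primes $p$ that lie below a prime $\PP$ of $K$ with Frobenius element $\sigma$. We fix one such $\PP$ for each $p$. By the Chebotarev density theorem, $\mathcal P$ has a density $\varrho>0$ in the primes. The residue field of $\PP$ is $\F_{p^L}$, and $\sigma$ acts on it as the $p$th power map.

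Write $\ord_p(\rho)$ for the multiplicative order of $\rho$ modulo $\PP$. Since $\nu^p\equiv\nu$ and $\theta^p\equiv\theta^{-1}$ modulo $\PP$, the indices
$$i_p(\nu)=\frac{p-1}{\ord_p(\nu)},\qquad i_p(\theta)=\frac{p+1}{\ord_p(\theta)}$$
are integers. We begin with a classical bound for small orders (cf. \cite{hooley}).

\begin{lemma}\label{small}
Let $\rho\in\mathcal S\cup\{\nu,\theta\}$ and $y\geq1$. There are $O(y^2)$ primes $p\in\mathcal P$ with $\ord_p(\rho)\leq y$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_1/\rho_2$, where $\rho_1$ and $\rho_2$ are products of roots. If $\ord_p(\rho)=k$, then $p$ divides the norm of $\rho_1^k-\rho_2^k$. This norm is a nonzero integer of size $e^{O(k)}$, so it has $O(k)$ prime factors. Now sum over $k\leq y$.
\end{proof}

The next statement is the effective Chebotarev theorem of Lagarias and Odlyzko \cite{lo}, in the form given in \cite[Th\'eor\`eme 4]{serre}. It is proved there under the hypothesis that every zero of $\zeta_\Omega(s)$ with $0<\Re s<1$ has real part $1/2$. By \cite{erh} (or \cite[Theorem 1.1]{erh2}), this holds for every number field $\Omega$.

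\begin{lemma}[Lagarias, Odlyzko, Serre]\label{cheb}
Let $\Omega/F$ be a Galois extension of number fields, and let $\mathcal C$ be a conjugacy class in its Galois group. For $x\geq2$, the number of unramified primes of $F$ of norm at most $x$ with Frobenius class $\mathcal C$ is
$$\frac{|\mathcal C|}{[\Omega:F]}\Bigl(\operatorname{Li}(x)+O\bigl(x^{1/2}(\log|\operatorname{disc}\Omega|+[\Omega:\Q]\log x)\bigr)\Bigr),$$
with an absolute implied constant.
\end{lemma}

To bound the two indices, we first show that they are usually smooth, and then bound the smooth part of $p^L-1$. The first step follows Hooley \cite{hooley}; see \cite{roskam2} for the analogue with $p+1$. The same two steps are used for orders modulo composite integers by Thompson \cite{thompson}, building on Li and Pomerance \cite{lp}.

\begin{lemma}\label{index}
Fix $0<\eta<1/4$ and $\rho\in\{\nu,\theta\}$. The number of $p\in\mathcal P\cap(x,2x]$ for which $i_p(\rho)$ has a prime factor $q>x^\eta$ is $o(x/\log x)$.
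\end{lemma}

\begin{proof}
Define $\epsilon=\pm1$ by $\sigma\rho=\rho^\epsilon$. If $q\mid i_p(\rho)$, then
\begin{equation}\label{kummer}
p\equiv\epsilon\pmod q,\qquad \rho^{(p-\epsilon)/q}\equiv1\pmod\PP.
\end{equation}
If $q>x^{1/2}\log x$, then $\ord_p(\rho)\ll x^{1/2}/\log x$. By Lemma \ref{small}, this happens for $O(x/\log^2x)$ primes $p$. By the Brun--Titchmarsh inequality and Mertens' theorem, the range $x^{1/2}/\log^3x<q\leq x^{1/2}\log x$ contributes
$$\ll\sum_q\frac{x}{q\log x}\ll\frac{x\log\log x}{\log^2x}.$$

Now suppose that $x^\eta<q\leq x^{1/2}/\log^3x$. Fix a primitive $q$th root of unity $\zeta$ and a $q$th root $y$ of $\rho$. Let $F$ be the fixed field of $\sigma$, and let $\Omega=K(\zeta,y)$. The conjugates of $\rho$ over $F$ are among $\rho^{\pm1}$, so $\Omega/F$ is Galois. Since $\rho$ is not a root of unity and $q$ is large, $\rho$ is not a $q$th power in $K$. Thus $[K(y):K]=q$. Also $[K(\zeta):K]=q-1$, and so $[\Omega:F]\geq q(q-1)$. The field $\Omega$ is unramified outside $q$ and a fixed finite set of primes. Hensel's bound for the different (see \cite[Section 1]{serre}) therefore gives $\log|\operatorname{disc}\Omega|\ll[\Omega:\Q]\log q$.

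Let $p$ satisfy \eqref{kummer}. The prime $\mathfrak p=\PP\cap F$ has norm $p$ and is unramified in $\Omega$, and $\PP$ is the only prime of $K$ above it. Let $\mathfrak Q$ be any prime of $\Omega$ above $\mathfrak p$, and let $\tau$ be its Frobenius element over $F$. Then $\tau|_K=\sigma$ and $\tau\zeta=\zeta^p=\zeta^\epsilon$. Moreover, $\tau y=\zeta^ky^\epsilon$ for some $k$, while
$$\tau y\equiv y^p=y^\epsilon\rho^{(p-\epsilon)/q}\equiv y^\epsilon\pmod{\mathfrak Q}.$$
The $q$th roots of unity are distinct modulo $\mathfrak Q$, so $\tau y=y^\epsilon$. Hence the Frobenius class of $\mathfrak p$ is a single element that does not depend on $p$. By Lemma \ref{cheb}, there are $O(x/q^2+x^{1/2}\log x)$ such primes $p\leq2x$. Summing over $q$ gives $O(x^{1-\eta}+x/\log^2x)$.
\end{proof}

Put
$$\kappa=\frac1{15\cdot2^d},\qquad T_p=p^L-1.$$
Given $0<\eta\leq\kappa$, let $s(p)$ be the largest $p^\eta$-smooth divisor of $T_p$. We say that $p\in\mathcal P$ is \textit{good} if
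\begin{enumerate}
\item[(G1)] $\ord_p(\rho)\geq p^{1/3}$ for every $\rho\in\mathcal S$;
\item[(G2)] $s(p)\leq p^\kappa$;
\item[(G3)] $i_p(\nu)\leq p^\kappa$ and $i_p(\theta)\leq p^\kappa$.
\end{enumerate}

\begin{lemma}\label{good}
If $\eta$ is sufficiently small, then for all large $x$ there are at least $\varrho x/(2\log x)$ good primes in $(x,2x]$.
\end{lemma}

\begin{proof}
The set $\mathcal P\cap(x,2x]$ has $(\varrho+o(1))x/\log x$ elements. By Lemma \ref{small}, condition (G1) fails for $O(x^{2/3})$ of them.

For (G2), let $y=(2x)^\eta$. The congruence $z^L\equiv1$ has at most $2L$ solutions modulo any prime power. Suppose first that $\ell^k\mid T_p$ for some $\ell\leq y$ with $\ell^k>x^{1/2}$. Then $T_p$ is divisible by the largest power of $\ell$ not exceeding $x^{1/2}$, and this power exceeds $x^{1/2}/y$. So there are $O(x^{1/2}y^2)=o(x/\log x)$ such primes $p$. Summing over the other primes $p$ and using the Brun--Titchmarsh inequality, we have
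$$\sum_p\log s(p)\ll\frac x{\log x}\sum_{\ell\leq y}\sum_{k\geq1}\frac{\log\ell}{\varphi(\ell^k)}\ll\eta x$$
for large $x$, where the implied constants depend only on $L$. Thus (G2) fails for $O((\eta/\kappa)x/\log x)$ of them. This is at most $\varrho x/(4\log x)$ if $\eta$ is small enough.

Finally, Lemma \ref{index} shows that both indices are $p^\eta$-smooth, apart from $o(x/\log x)$ exceptions. They divide $T_p$, since $L$ is even. Hence they divide $s(p)$, and (G3) follows from (G2).
\end{proof}

From now on, we fix $\eta\leq\kappa$ as in Lemma \ref{good}.

\section{Key lemma}

For $p\in\mathcal P$, the reductions of $V(n)$ and $W(n)$ modulo $\PP$ lie in $\F_p$ and have period $T_p$. Let $I_p$ be the indicator function of the set of $n$ for which
$$W(n)\equiv-V(n)\not\equiv0\pmod\PP.$$
If $I_p(n)=1$, then $p\mid u_n$. Our sieve depends on the following description of $I_p$.

\begin{lemma}\label{key}
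For every sufficiently large good prime $p$, we have
$$I_p(n)=\frac1{p-1}+\sum_{m\bmod T_p}a_p(m)\,e(mn/T_p),\qquad\text{where }|a_p(m)|\leq p^{-1-8\kappa}.$$
\end{lemma}

The proof requires two facts about finite fields. The first is a weak form of a known bound for the zeros of sparse equations (cf. \cite[Lemma 7]{cfklls}). We include a short proof.

\begin{lemma}\label{zeros}
Let $A_1,\dots,A_r,g_1,\dots,g_r$ be nonzero elements of a field with $T+1$ elements, and let $H$ be a positive integer. Suppose that $g_i/g_j$ has order at least $H$ whenever $i\neq j$. Then the proportion of $k\in\Z/T\Z$ with $\sum_iA_ig_i^k=0$ is at most $2H^{-1/2^{r-1}}$.
\end{lemma}

\begin{proof}
We use induction on $r$. There are no solutions when $r=1$. Let $r\geq2$, and let $Z$ be the set of solutions. If $0<h<H$ and both $k$ and $k+h$ lie in $Z$, then
$$\sum_{i<r}A_i(g_i^h-g_r^h)g_i^k=0,$$
and all the coefficients here are nonzero. So the proportion of such $k$ is at most $2H^{-1/2^{r-2}}$. By the Cauchy--Schwarz inequality,
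$$\Bigl(\frac{|Z|}T\Bigr)^2\leq\E_k\Bigl(\frac1H\sum_{h=0}^{H-1}\mathbf 1_Z(k+h)\Bigr)^2\leq\frac1H+2H^{-1/2^{r-2}}\leq4H^{-1/2^{r-2}}.\qedhere$$
\end{proof}

The second is the Riemann Hypothesis for Dirichlet $L$-functions over $\F_p[Y]$ (see \cite[Chapters 4 and 9]{rosen}), applied to the linear coefficient.

\begin{lemma}[Weil]\label{weil}
If $\Psi$ is a nonprincipal Dirichlet character of $\F_p[Y]$ to a modulus of degree $r$, then $|\sum_{t\in\F_p}\Psi(Y-t)|\leq(r-1)\sqrt p$.
\end{lemma}

Below, $\Tr$ denotes the trace from $\F_{p^2}$ to $\F_p$.

\begin{corollary}\label{charsum}
Let $p$ be odd, let $\chi$ be a nontrivial character of $\F_p^\times$, and let $\mathcal H$ be a subgroup of index $k$ in $\F_{p^2}^\times/\F_p^\times$. If $w_1,w_2\in\F_{p^2}$ are linearly independent over $\F_p$, then
$$\bigl|\E_{z\in\mathcal H}\,\chi(\Tr(zw_1))\,\overline\chi(\Tr(zw_2))\bigr|\leq2k/\sqrt p.$$
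\end{corollary}

\begin{proof}
The summand is unchanged when $z$ is multiplied by an element of $\F_p^\times$, so the average is well defined. We detect membership in $\mathcal H$ with the $k$ characters that are trivial on it. It then suffices to show that
$$\Bigl|\sum_{z\in\F_{p^2}^\times/\F_p^\times}\psi(z)\chi(\Tr(zw_1))\,\overline\chi(\Tr(zw_2))\Bigr|\leq2\sqrt p$$
for every character $\psi$ of $\F_{p^2}^\times/\F_p^\times$. Replacing $z$ by $z/w_2$, we may assume that $w_2=1$ and $w_1\notin\F_p$.

Choose $\iota\neq0$ with $\iota^p=-\iota$. The class of $\iota$ contributes nothing, since $\Tr\iota=0$. The other classes are represented by the elements $1+t\iota$ with $t\in\F_p$, each of which has trace $2$. Also
$$\Tr((1+t\iota)w_1)=\Tr w_1+t\,\iota(w_1-w_1^p)$$
is a nonconstant linear function of $t$. Let $t_0\in\F_p$ be its zero. Up to a factor of modulus $1$, our sum is $\sum_t\Psi(Y-t)$, where
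$$\Psi(P)=\psi\bigl(P(-1/\iota)\bigr)\,\chi\bigl(P(t_0)\bigr).$$
This is a Dirichlet character modulo $(Y^2-\iota^{-2})(Y-t_0)$, and it is nonprincipal because $\chi$ is nontrivial. Lemma \ref{weil} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
We work in the residue field $\F_{p^L}$ and write $T=T_p$. Unless stated otherwise, averages are over $\Z/T\Z$. We will apply Lemma \ref{zeros} with $r\leq d-1$ and $H=\lfloor p^{1/3}\rfloor$. Its bound is then $O(p^{-20\kappa})$, because $20\kappa=1/(3\cdot2^{d-2})$. In particular, (G1) implies that
\begin{equation}\label{vanish}
\frac1T\#\{n\bmod T:V(n)W(n)=0\}\ll p^{-20\kappa}.
\end{equation}

Let $\xi$ be an additive character of $\Z/T\Z$. By orthogonality of the characters $\chi$ of $\F_p^\times$,
\begin{equation}\label{expand}
\E_nI_p(n)\xi(n)=\frac1{p-1}\sum_\chi\chi(-1)S(\chi),
\end{equation}
where
$$S(\chi)=\E_n\,\chi(W(n))\,\overline\chi(V(n))\,\xi(n).$$
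For the trivial character $\chi_0$, the estimate \eqref{vanish} gives
\begin{equation}\label{trivial}
S(\chi_0)=\mathbf 1_{\xi=1}+O(p^{-20\kappa}).
\end{equation}
We treat the other characters by shifting $n$ in three ways.

First, let $h_1=T/(p-1)$. Raising to the power $h_1$ is the norm map from $\F_{p^L}$ to $\F_p$. Therefore
$$V(n+h_1)=\Bigl(\prod_i\beta_i\Bigr)^{L/a}V(n),\qquad W(n+h_1)=\Bigl(\prod_j\gamma_j\Bigr)^{L/b}W(n),$$
and so $S(\chi)=\chi(\nu)\xi(h_1)S(\chi)$. At most $i_p(\nu)$ characters take a prescribed value at $\nu$. By (G3), it follows that
\begin{equation}\label{few}
\#\{\chi:S(\chi)\neq0\}\leq p^\kappa.
\end{equation}

Second, fix $\chi\neq\chi_0$ and let $h_2=p^a-1$. Each $\beta_i$ lies in $\F_{p^a}$, so $V(n+kh_2)=V(n)$ for all $k$. We replace $n$ by $n+kh_2$ in $S(\chi)$, average over $k$, and apply the Cauchy--Schwarz inequality in $n$. This yields
\begin{align}\notag
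|S(\chi)|^2&\leq\E_n\bigl|\E_k\,\chi(W(n+kh_2))\,\xi(kh_2)\bigr|^2\\
&\leq\E_k\bigl|\E_n\,\chi(W(n+kh_2))\,\overline\chi(W(n))\bigr|.\label{vdc}
\end{align}

Third, let $h_3=T/(p^2-1)$, and put
$$w(n)=\sum_{j\text{ even}}C_j\gamma_j^n,\qquad z_0=\Bigl(\prod_{j\text{ even}}\gamma_j\Bigr)^{L/b}.$$
Since $b$ is even, both lie in $\F_{p^2}$, and $W(n)=\Tr w(n)$. Raising to the power $h_3$ is the norm map from $\F_{p^L}$ to $\F_{p^2}$, which sends $\gamma_j$ to $z_0$ for every even $j$. Hence $w(n+th_3)=z_0^tw(n)$. The map $z\mapsto z/z^p$ is injective on the group $\F_{p^2}^\times/\F_p^\times$ of order $p+1$, and it sends $z_0$ to $\theta$. So $z_0$ generates a subgroup $\mathcal H$ of index $i_p(\theta)\leq p^\kappa$. Replacing $n$ by $n+th_3$ in \eqref{vdc} and averaging over $t$, we obtain
$$|S(\chi)|^2\leq\E_{k,n}\bigl|\E_{z\in\mathcal H}\,\chi\bigl(\Tr(z\,w(n+kh_2))\bigr)\,\overline\chi\bigl(\Tr(z\,w(n))\bigr)\bigr|.$$
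If $w(n+kh_2)$ and $w(n)$ are linearly independent over $\F_p$, then Corollary \ref{charsum} bounds the inner average by $2p^{\kappa-1/2}\ll p^{-20\kappa}$.

It remains to count the pairs $(k,n)$ for which they are dependent. If $w(n)=0$, then $W(n)=0$, and such $n$ are covered by \eqref{vanish}. Fix $n$ with $w(n)\neq0$. Dependence then means that
$$0=w(n+kh_2)\,w(n)^p-w(n+kh_2)^p\,w(n)=\sum_{j\bmod b}A_j\Bigl(\frac{\gamma_{j+a}}{\gamma_j}\Bigr)^k,$$
where $A_j=C_j\gamma_j^nw(n)^p$ for even $j$ and $A_j=-C_j\gamma_j^nw(n)$ for odd $j$. Here we have used $\gamma_j^{h_2}=\gamma_{j+a}/\gamma_j$. All the $A_j$ are nonzero, and the quotient of any two of the $b$ bases is the reduction of an element of $\mathcal S$. By (G1) and Lemma \ref{zeros}, the proportion of such $k$ is $O(p^{-20\kappa})$.

We conclude that $S(\chi)\ll p^{-10\kappa}$ for every $\chi\neq\chi_0$. Together with \eqref{expand}, \eqref{trivial} and \eqref{few}, this gives
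$$\E_nI_p(n)\xi(n)=\frac{\mathbf 1_{\xi=1}}{p-1}+O(p^{-1-9\kappa}).$$
The lemma follows by Fourier inversion.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{general}}

We now sieve with widely separated blocks of good primes, in the manner of the Brun--Hooley sieve (cf. \cite{fh}). Let $\mathcal B(X)$ be the set of good primes in $(X,X^{1+\eta}]$, and put
$$R_X(n)=\sum_{p\in\mathcal B(X)}I_p(n).$$
The next lemma shows that each block removes a fixed proportion of every residue class to a smooth modulus. The modulus may be arbitrarily large.

\begin{lemma}\label{block}
There are constants $t,c\in(0,1)$ with the following property. If $X$ is sufficiently large, $M$ is any $X^\eta$-smooth positive integer and $r$ is any integer, then the mean value of $(1-tR_X(n))^2$ over $n\equiv r\pmod M$ is at most $1-c$.
\end{lemma}

\begin{proof}
Write $\E'$ for the mean over $n\equiv r\pmod M$. In this proof, $p$ and $q$ run over $\mathcal B(X)$, and all $o(1)$ terms are uniform in $M$ and $r$. Let $\mu=\sum_p1/(p-1)$. By Lemma \ref{good} and Mertens' theorem, there is a constant $\mu_0>0$ such that $\mu_0\leq\mu\leq1$ for all large $X$.

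Put $g_p=I_p-1/(p-1)$. For rational $\lambda$, we have $\E'e(\lambda n)=0$ unless $M\lambda\in\Z$. Since $M$ is $X^\eta$-smooth, $\gcd(T_p,M)$ divides $s(p)$. Lemma \ref{key} and (G2) therefore give
\begin{equation}\label{first}
|\E'g_p|\leq\gcd(T_p,M)\,p^{-1-8\kappa}\leq p^{-1-7\kappa}.
\end{equation}
In particular, $\E'R_X=\mu+o(1)$.

For the second moment, consider the homomorphism $(m,m')\mapsto m/T_p+m'/T_q$ from $\Z/T_p\Z\times\Z/T_q\Z$ to $\Q/\Z$. Its kernel has order $\gcd(T_p,T_q)$, and its image is cyclic of order $\lcm(T_p,T_q)$. At most $s(p)s(q)$ elements of the image are annihilated by $M$. Set
$$D(p,q)=\gcd(T_p/s(p),T_q),$$
so that $\gcd(T_p,T_q)\leq s(p)D(p,q)$. By Lemma \ref{key} and (G2),
\begin{equation}\label{second}
|\E'g_pg_q|\leq(pq)^{-1-8\kappa}s(p)^2s(q)D(p,q)\leq p^{-1-6\kappa}X^{-1-7\kappa}D(p,q).
\end{equation}

Fix $p$. Every prime factor of $T_p/s(p)$ exceeds $p^\eta$, so this integer is odd and has at most $L/\eta$ prime factors, counted with multiplicity. Thus $D(p,q)$ takes at most $2^{L/\eta}$ values as $q$ varies. For each value $D$, the congruence $q^L\equiv1\pmod D$ confines $q$ to at most $L^{L/\eta}$ residue classes modulo $D$. Hence
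$$\#\{q:D(p,q)=D\}\leq L^{L/\eta}\Bigl(\frac{X^{1+\eta}}D+1\Bigr).$$
Call the ordered pair $(p,q)$ \textit{close} if $D(p,q)>X^{1+\eta}$. With $\Gamma=2(2L)^{L/\eta}$, we have shown that
\begin{equation}\label{close}
\#\{q:(p,q)\text{ is close}\}\leq\Gamma,\qquad\sum_{q:\,(p,q)\text{ not close}}D(p,q)\leq\Gamma X^{1+\eta}.
\end{equation}

For close pairs we use $I_pI_q\leq I_p$. Their contribution to $\E'R_X^2$ is then at most $\Gamma\,\E'R_X=\Gamma\mu+o(1)$. For the other pairs we write
$$I_pI_q=\frac1{(p-1)(q-1)}+\frac{g_p}{q-1}+\frac{g_q}{p-1}+g_pg_q.$$
By \eqref{first}, the first three terms contribute at most $\mu^2+o(1)$. By \eqref{second}, \eqref{close} and the inequality $\eta\leq\kappa$, the last term contributes at most $\Gamma\sum_pp^{-1-6\kappa}=o(1)$. Since $\mu\leq1$, we obtain
$$\E'R_X^2\leq(\Gamma+1)\mu+o(1).$$
Taking $t=1/(\Gamma+1)$ gives $\E'(1-tR_X)^2\leq1-t\mu+o(1)$. So the lemma holds with $c=t\mu_0/2$.
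\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $X_1$ so large that Lemma \ref{block} holds for all $X\geq X_1$, and define $X_{j+1}=X_j^{2L/\eta}$. The blocks $\mathcal B(X_j)$ are disjoint. For large $N$, let $J$ be the largest integer with $X_J^{8L+8}\leq N^{1/2}$, so that
$$J=\frac{\log\log N}{\log(2L/\eta)}+O(1).$$
Put
$$\Lambda_j(n)=\frac{1+(1-tR_{X_j}(n))^2}2,\qquad\Lambda(n)=\prod_{j\leq J}\Lambda_j(n).$$
We always have $\Lambda_j(n)\geq1/2$, and $\Lambda_j(n)=1$ if no prime of $\mathcal B(X_j)$ divides $u_n$. Thus, if $u_n$ is divisible by at most $k$ primes, then
\begin{equation}\label{lower}
\Lambda(n)\geq2^{-k}.
\end{equation}

We first bound the mean of $\Lambda$ over a full period. Let $M_j$ be the least common multiple of the $T_p$ for $p$ in the first $j$ blocks, with $M_0=1$. Each such $T_p$ is less than $X_j^{2L}=X_{j+1}^\eta$, so $M_j$ is $X_{j+1}^\eta$-smooth. The function $\Lambda_1\cdots\Lambda_j$ is nonnegative and is constant on each residue class modulo $M_j$. By Lemma \ref{block}, the mean of $\Lambda_{j+1}$ on each of these classes is at most $1-c/2$. By induction,
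\begin{equation}\label{mean}
\E_n\Lambda(n)\leq(1-c/2)^J\ll(\log N)^{-2\delta},\qquad\text{where }\delta=\frac{-\log(1-c/2)}{2\log(2L/\eta)}>0.
\end{equation}

Next we pass to the interval $[1,N]$. The function $\Lambda_j=1-tR_{X_j}+\frac12t^2R_{X_j}^2$ is a linear combination of products of at most two of the $I_p$ with $p\in\mathcal B(X_j)$. Each such product has a period at most $X_j^{4L}$, and the absolute values of the coefficients sum to at most $(1+|\mathcal B(X_j)|)^2\leq X_j^4$. Let $Z=X_1\cdots X_J$, so that $Z\leq X_J^2$. Then $\Lambda$ is a linear combination of $\{0,1\}$-valued functions, each with a period at most $Z^{4L}$, and the absolute values of the coefficients sum to at most $Z^4$. The sum of one of these functions over $n\leq N$ differs from $N$ times its mean by at most its period. Using \eqref{mean}, we obtain
$$\sum_{n\leq N}\Lambda(n)\leq N\,\E_n\Lambda(n)+Z^{4L+4}\ll\frac N{(\log N)^{2\delta}}+N^{1/2}.$$
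By \eqref{lower}, every $n$ counted in \eqref{mainbound} satisfies $\Lambda(n)\geq2^{-\delta\log\log N}\geq(\log N)^{-\delta}$. The number of such $n$ is therefore $O(N/(\log N)^\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The polynomial $f$ is irreducible, so $u_n=\sum_ic_i\alpha_i^n$ with coefficients $c_i$ that are conjugate over $\Q$. Since the sequence is not identically zero, none of them vanishes. For (H2), we take a permutation of cycle type $(1,d-1)$ if $d$ is odd, and of cycle type $(2,d-2)$ if $d$ is even and $d\geq6$.

To verify (H1), let $U$ be the $\Q$-span of the vectors $(k_1,\dots,k_d)\in\Z^d$ with $\sum_ik_i=0$ and $\prod_i\alpha_i^{k_i}=1$. This is an $S_d$-stable subspace of the space of vectors with sum zero, and the latter is an irreducible representation. Suppose that $U\neq0$. Then $U$ contains $(1,-1,0,\dots,0)$, so $\alpha_1/\alpha_2$ is a root of unity. It therefore generates an abelian extension of $\Q$, and hence is fixed by $A_d$.

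If $d\geq5$, the cycle $(2\,3\,4)$ gives $\alpha_1/\alpha_2=\alpha_1/\alpha_3$, which is false. If $d=3$, the cycle $(1\,2\,3)$ gives $\alpha_1/\alpha_2=\alpha_2/\alpha_3=\alpha_3/\alpha_1$. This common value is a primitive cube root of unity, so $f$ has the excluded form $Y^3-m$. Thus $U=0$, which proves (H1) and also shows that the sequence is non-degenerate. The result now follows from Theorem \ref{general}.
\end{proof}

\end{document}
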